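\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tg}{\tilde{\gamma}}
\newcommand{\td}{\tilde{\delta}}
\newcommand{\Iw}{\mathcal{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[Base change for covering groups]{Twisted orbital integrals on
covering groups and Base change of genuine cuspidal representations}
\author{Claude}
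\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a number field containing the $n$-th roots of unity, and let
$\tG$ be an $n$-fold Brylinski--Deligne cover of a split connected
reductive $F$-group $G$ with Weyl group $W$. Let $E$ be a Galois extension
of $F$ of degree prime to $2n|W|$. Let $\pi$ be a genuine cuspidal
automorphic representation of $\tG(\A_F)$. Assuming that $\pi$ is
supercuspidal at two places which split completely in $E$, we prove that
there is a genuine cuspidal representation of $\tG(\A_E)$ which is the base
change of $\pi$ at almost all places. We also prove a version for non-split
groups, at the completely split places.
\end{abstract}
\maketitle

\section{Introduction}
Let $n$ be a positive integer, and let $F$ be a number field containing the
group $\mu_n$ of $n$-th roots of unity. Let $G$ be a connected reductive
group over $F$. J.-L.~Brylinski and P.~Deligne classified the central
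extensions of $G$ by $K_2$, and attached to each of them an $n$-fold cover
$\tG(\A_F)$ of $G(\A_F)$ which splits over $G(F)$ (see \cite{BD01}).
M.~Weissman constructed $L$-groups for these covers \cite{Wei18}, and one
expects their genuine automorphic representations to obey the principle of
functoriality. Among the instances discussed by W.~T.~Gan and F.~Gao in
\cite{GG18} is base change: a genuine automorphic representation of
$\tG(\A_F)$ should lift to $\tG(\A_E)$, for a finite extension $E$ of $F$.
In this article we construct this lift for every Brylinski--Deligne cover of
every split group, under a condition on $[E:F]$ and the usual local
condition of the simple trace formula.

We need some notation to state the result. Let $W$ be the absolute Weyl
group of $G$. Let $d$ be the order of the group through which
${\rm Gal}(\overline F/F)$ acts on the based root datum of $G$, so that
$d=1$ for split $G$. When $G$ is split, an unramified genuine representation
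of $\tG(F_v)$ is given by a genuine character of the centre of a covering
torus. Its base change is obtained by composing this character with the
norm, which raises the Satake parameter to the power $[E_w:F_v]$ (see
Subsection \ref{local_bc}). Our main result is the following.

\begin{theorem}\label{main}
Let $\tG$ be an $n$-fold Brylinski--Deligne cover of $G$, and let $E$ be a
finite Galois extension of $F$ of degree prime to $2nd|W|$. Let $\pi$ be a
genuine cuspidal representation of $\tG(\A_F)$. Assume that
\begin{itemize}
\item[(H)] $\pi$ is supercuspidal at two finite places which split
completely in $E$, or $G_E$ is anisotropic modulo its centre.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item There is a genuine cuspidal representation $\Pi$ of $\tG(\A_E)$ such
that $\Pi_w\simeq\pi_v$ for almost all places $v$ which split completely in
$E$, and all $w\mid v$.
\item If $G$ is split, then $\Pi$ can be chosen so that $\Pi_w$ is the base
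change of $\pi_v$ for almost all places $v$ of $F$, and all $w\mid v$.
\end{enumerate}
\end{theorem}

A few comments on the hypotheses are in order. There is no restriction on
$n$, on the type of $G$, or on the extension by $K_2$. For instance, part
(2) applies to the cubic cover of $G_2$ in all degrees prime to $6$, and to
the $n$-fold cover of $E_8$ in all degrees prime to $210n$. The condition on
$[E:F]$ makes the restriction of the cover from $E$ to $F$ faithful, and it
removes the need for stabilization. The condition (H) lets us avoid the
continuous spectrum. We do not treat the remaining degrees, nor
representations which fail (H). Part (2) also holds for some non-split
groups. In particular it holds, with no local condition on $\pi$, for the
groups of type $G_2$, $F_4$ and $E_8$ which are compact at a real place
(Remark \ref{inner}).

For linear groups, cyclic base change is due to Langlands \cite{Lan80} for
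${\rm GL}_2$ and to Arthur--Clozel \cite{AC89} for ${\rm GL}_r$. Labesse
\cite{Lab99} treated more general groups under local hypotheses. A cover can
be handled by passing to a linear group whenever a global Shimura
correspondence is available. Such correspondences are given by Flicker
\cite{Fli80} and Flicker--Kazhdan \cite{FK86} for covers of ${\rm GL}_r$,
and by Gan--Ichino \cite{GI18} for the double cover of ${\rm Sp}_{2r}$. We
know of no earlier base change theorem for general covers, for example for
those of the exceptional groups. Our proof uses no Shimura correspondence.
It compares the cover over $F$ directly with the cover over $E$, and it
adapts three tools from the linear theory: the simple trace formula of
Deligne--Kazhdan \cite{DKV84}, Kottwitz's method for unit elements
\cite{Kot86}, and Labesse's elementary functions \cite{Lab90}.

Here is an outline of the proof. We may assume that ${\rm Gal}(E/F)$ has
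prime order $l$, with generator $\sigma$. We first define a norm map on the
cover, and we match individual orbital integrals with twisted orbital
integrals. For the units of the spherical Hecke algebras, both integrals
count fixed points on a set of lattices, each point being weighted by an
$n$-th root of unity. Kottwitz's bijection between the two sets of fixed
points can be realized by an element of $l$-power order. Since $l\nmid n$,
such an element does not change the weights. This leads to an identity of
traces, and a positivity argument gives part (1). At an inert place,
elementary functions let us prescribe an exponent of the Jacquet module of
$\Pi_w$. An extremal exponent forces $\Pi_w$ to be unramified, but only up
to an automorphism of the cover. We correct these automorphisms by a global
one, and a finiteness argument gives part (2).

The article is organized as follows. Section \ref{prelim} fixes the
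conventions on covers. In Section \ref{unram} we review unramified
representations and prove the lemma on extremal exponents. The norm map is
constructed in Section \ref{norm}, and the local comparisons are made in
Section \ref{orbital}. The two parts of Theorem \ref{main} are proved in
Sections \ref{global} and \ref{inert}.

\section{Preliminaries}\label{prelim}
\subsection{}
We fix a central extension $\overline G$ of $G$ by $K_2$ over $F$, and an
injective character $\varepsilon:\mu_n\to\mathbb{C}^\times$. For a
non-archimedean local field $L$, we write $\oo_L$ for its ring of integers
and $\mathfrak{p}_L$ for the maximal ideal. An element of $G$ is
\emph{strongly regular} if its centralizer is a maximal torus. It is
\emph{elliptic} if, in addition, this torus is anisotropic modulo the centre
of $G$.

\subsection{Covering groups}\label{covers}
The reference for this subsection is \cite[Section 10]{BD01}. Let $L$ be a
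finite extension of a completion $F_v$. Pushing out $\overline G(L)$ by the
Hilbert symbol $K_2(L)\to\mu_n$ gives a topological central extension
$$1\longrightarrow\mu_n\longrightarrow\tG(L)\longrightarrow
G(L)\longrightarrow1.$$
A tilde over a subgroup denotes its inverse image, and a tilde over an
element denotes a lift. The points of a unipotent algebraic subgroup lift
uniquely to a subgroup of $\tG(L)$.

Let $L'/L$ be an extension of degree $m$. We have $(a,b)_{L'}=(a,b)_L^m$ for
$a,b\in L^\times$. Hence the map $\overline G(L)\to\overline G(L')$ induces
$$i:\tG(L)\longrightarrow\tG(L'),\qquad i(\zeta)=\zeta^m\quad(\zeta\in\mu_n).$$
If $m$ is prime to $n$, then $i$ is an isomorphism onto the inverse image of
$G(L)$. If $L'/L$ is Galois, its Galois group acts on $\tG(L')$, and it
fixes $\mu_n$ and the image of $i$ pointwise.

The group $G$ and the extension $\overline G$ extend to a reductive group
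scheme and a central extension over a ring of $S$-integers in which $n$ is
invertible. We fix such a model, and we call the finite places outside this
set \emph{tame}. If $v$ is tame and $L/F_v$ is unramified, the image of
$\overline G(\oo_L)$ in $\tG(L)$ is a lift of $K_L=G(\oo_L)$. We identify
$K_L$ with this lift. These lifts are compatible with $i$ and with the
Galois action.

The group $\tG(\A_F)$ is the restricted product of the groups $\tG(F_v)$,
divided by the kernel of the product map $\bigoplus_v\mu_n\to\mu_n$. By the
reciprocity law, the image of $\overline G(F)$ is a lift of $G(F)$. The same
holds over a Galois extension $E$, compatibly with $i$ and with
${\rm Gal}(E/F)$.

\subsection{Genuine representations and test functions}\label{test}
A representation is \emph{genuine} if $\mu_n$ acts by $\varepsilon$. A
\emph{test function} is a smooth compactly supported function with
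$f(\zeta g)=\varepsilon(\zeta)^{-1}f(g)$. Convolutions and the operators
$\pi(f)$ are defined by integration over the linear group, and
$f^*(g)=\overline{f(g^{-1})}$. If $J$ is a compact open subgroup of $\tG(L)$
meeting $\mu_n$ trivially, then $e_J$ denotes the idempotent test function
which projects onto the $J$-fixed vectors. We normalize $\vol(K_L)=1$.

A test function on a non-archimedean $\tG(L)$ is \emph{cuspidal} if
$\int_{U'}f(xuy)\,du=0$ for all $x,y$ and for the unipotent radical $U'$ of
every proper parabolic subgroup. This property is preserved by translation
and by convolution. If $\tau$ is an irreducible unitary supercuspidal
representation, there is a cuspidal $k$ with $\tau(k)\neq0$. Indeed, one
restricts the conjugate of a diagonal matrix coefficient to the subgroup on
which all rational characters have absolute value one.

\subsection{Cuspidal representations}\label{cusp}
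Let $A$ be the identity component of the real points of the maximal split
central torus of ${\rm Res}_{F/\mathbb{Q}}G$. It lifts uniquely to a
connected central subgroup of $\tG(\A_F)$. Let $R_F$ be the right regular
representation on the genuine square integrable functions on
$AG(F)\backslash\tG(\A_F)$. By a genuine cuspidal representation we mean an
irreducible summand of its cuspidal subspace. Requiring $A$ to act trivially
only amounts to a twist.

A test function acts on the cuspidal subspace by a Hilbert--Schmidt
operator. This is the theorem of Gelfand and Piatetski-Shapiro; the theory
of cusp forms is developed for covers in \cite[Chapter I]{MW95}. Every test
function is a finite sum of convolutions \cite{DM78}, so the operator is of
trace class. In particular, multiplicities are finite. Moreover, only
finitely many cuspidal representations have a given archimedean component
and a non-zero vector fixed by a given compact open subgroup of the finite
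part.

\section{Review of unramified representations}\label{unram}
\subsection{}
In this section $G$ is split over the local field $L$. Fix a pinning, with
Borel subgroup $B=T_0U$ and opposite unipotent radical $U^-$, and put
$Y=X_*(T_0)$. The extension $\overline G$ determines a $W$-invariant
quadratic form $Q$ on $Y$, with bilinear form $B_Q$. Set
$$Y_{Q,n}=\{y\in Y:B_Q(y,Y)\subseteq n\Z\},\qquad
n_\alpha=n/\gcd(n,Q(\alpha^\vee)).$$
The vectors $n_\alpha\alpha^\vee$ lie in $Y_{Q,n}$ and form a root system
with Weyl group $W$ (see \cite{McN12}, \cite{Wei18}). Its root lattice is
denoted by $P_0$. Its weight lattice is
$$P=\{p\in X_*(T_{0,\rm ad}):\langle\alpha,p\rangle\in n_\alpha\Z
\text{ for all roots }\alpha\},$$
and $Y_{Q,n}$ maps into $P$.

Using the lifts of the root subgroups, put
$w_\alpha(b)=x_\alpha(b)x_{-\alpha}(-b^{-1})x_\alpha(b)$ and
$h_\alpha(b)=w_\alpha(b)w_\alpha(1)^{-1}$. In $\tG(L)$ we have the standard
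relations (see \cite{BD01}, \cite{GG18})
\begin{equation}\label{relations}
h_\alpha(b)h_\alpha(c)=(b,c)^{Q(\alpha^\vee)}h_\alpha(bc),\qquad
[y(b),y'(c)]=(b,c)^{B_Q(y,y')}.
\end{equation}

\begin{lemma}\label{outer}
Let $a\in P\otimes L^\times$. Conjugation by the image of $a$ in
$T_{0,\rm ad}(L)$ lifts to a unique automorphism of $\tG(L)$ which fixes
$\tT_0(L)$ pointwise. If $a$ comes from $Y_{Q,n}\otimes L^\times$, this
automorphism is inner.
\end{lemma}
\begin{proof}
Any lift preserves the lifted root subgroups. Together with $\tT_0(L)$ they
generate $\tG(L)$, which gives uniqueness. By \eqref{relations}, the lifts
of $y(b)$ with $y\in Y_{Q,n}$ are central in $\tT_0(L)$. This gives the last
assertion.

Let $\tG_{\rm sc}(L)$ be the pull-back of the cover to the simply connected
cover of the derived group. An extension of $G_{\rm sc}$ by $K_2$ is
determined by its quadratic form up to a unique isomorphism
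\cite[Theorem 4.7]{BD01}. So $T_{0,\rm ad}(L)$ acts on $\tG_{\rm sc}(L)$,
and conjugation by $\tT_0(L)$ factors through this action. The element $a$
sends $h_\alpha(b)$ to $h_\alpha(bc)h_\alpha(c)^{-1}$, where $c=\alpha(a)$.
Since $c$ is an $n_\alpha$-th power, this equals $h_\alpha(b)$. Thus $a$
fixes $\tT_{0,\rm sc}(L)$ pointwise. Now $\tG(L)$ is the quotient of
$\tG_{\rm sc}(L)\rtimes\tT_0(L)$ by the antidiagonal copy of
$\tT_{0,\rm sc}(L)$, and the automorphism $(x,t)\mapsto(a(x),t)$ descends to
it.
\end{proof}

\subsection{Principal series}\label{ps}
For the rest of this section, $L$ is unramified over $F_v$, where $v$ is a
tame place at which $G$ splits, and the pinning is defined over
$\oo_{F_v}$. Let $\varpi$ be a uniformizer of $F_v$, and let $q$ be the
cardinality of the residue field of $L$. We write $K=K_L$, and we denote by
$\Iw=U(\oo_L)T_0(\oo_L)U^-(\mathfrak{p}_L)$ the Iwahori subgroup.

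Let $\Lambda_L$ be the inverse image of $\{y(\varpi):y\in Y_{Q,n}\}$. It is
central in $\tT_0(L)$, and $\Lambda_LT_0(\oo_L)$ is a maximal abelian
subgroup of $\tT_0(L)$. The map
$n_\alpha\alpha^\vee\mapsto h_\alpha(\varpi^{n_\alpha})$ extends to a
$W$-equivariant homomorphism $h:P_0\to\Lambda_L$. For a genuine character
$\chi$ of $\Lambda_L$, we put
$$\chi_\alpha=\chi(h_\alpha(\varpi^{n_\alpha})),\qquad
I(\chi)={\rm Ind}_{\Lambda_LT_0(\oo_L)U(L)}^{\tG(L)}(\delta_B^{1/2}\chi),$$
where $\chi$ is extended trivially to $T_0(\oo_L)U(L)$. An \emph{exponent}
of an admissible representation $\tau$ is an eigencharacter of $\Lambda_L$
on the $T_0(\oo_L)$-invariants of the normalized Jacquet module $\tau_U$. By
Frobenius reciprocity, an irreducible $\tau$ with exponent $\chi$ embeds in
$I(\chi)$.

We use the following standard facts. For linear groups see \cite{Cas80}, and
for covers see \cite{Sav04}, \cite{McN12} and \cite{Gao18}.
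\begin{enumerate}
\item[(U1)] The representation $I(\chi)$ has finite length and is generated
by $I(\chi)^{\Iw}$. The space $I(\chi)^K$ is spanned by a function $\phi_K$
with $\phi_K(1)=1$. Let $\pi(\chi)$ be the irreducible subquotient with a
$K$-fixed vector. Every irreducible genuine representation with a $K$-fixed
vector is of this form, for a unique $W$-orbit of $\chi$.
\item[(U2)] Let $t\in\Lambda_L$ be \emph{strictly dominant}, that is,
$|\alpha(t)|<1$ for all $\alpha>0$. Let $f_t$ be the $\Iw$-bi-invariant test
function supported on $\mu_n\Iw t\Iw$ with
$f_t(t)=\delta_B^{1/2}(t)/\vol(\Iw)$. For admissible $\tau$, the projection
$\tau^{\Iw}\to(\tau_U)^{T_0(\oo_L)}$ is an isomorphism, and it carries
$\tau(f_t)$ to the action of $t$.
\item[(U3)] Choose representatives $\dot w\in K$ for $w\in W$. The space
$I(\chi)^{\Iw}$ has a basis $(\phi_x)_{x\in W}$, where $\phi_x$ is supported
on $\Lambda_LU(L)\dot x^{-1}\Iw$ and $\phi_x(\dot x^{-1})=1$. For $\chi$ in
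a non-empty open set, the integrals
$$\lambda_w(\phi)=\int_{U\cap wU^-w^{-1}}\phi(\dot w^{-1}u)\,du$$
converge and define $U(L)$-invariant functionals. The matrix
$(\lambda_w(\phi_x))$ is unitriangular, and one has the
Gindikin--Karpelevich formula
$$\lambda_w(\phi_K)=\prod_{\alpha>0,\ w\alpha<0}
\frac{1-q^{-1}\chi_\alpha}{1-\chi_\alpha}.$$
\end{enumerate}

\subsection{Unramified base change}\label{local_bc}
Let $m=[L:F_v]$ be prime to $n$, so that $i:\Lambda_{F_v}\to\Lambda_L$ is an
isomorphism. For a genuine character $\chi$ of $\Lambda_{F_v}$, the formula
\begin{equation}\label{bc_char}
\chi_L(i(t))=\chi(t)^m
\end{equation}
defines a genuine character of $\Lambda_L$. It is the composite of $\chi$
with the norm, since the product of the Galois conjugates of $i(t)$ is
$i(t^m)$. The \emph{base change} of $\pi(\chi)$ is $\pi(\chi_L)$. This
operation is transitive in towers. The genuine characters form a torsor
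under the dual torus ${\rm Hom}(Y_{Q,n},\mathbb{C}^\times)$, and we have
$(s\chi)_L=s^m\chi_L$ for $s$ in this torus.

\subsection{Extremal exponents}
We call $\chi$ \emph{extremal} if $|\chi_\alpha|\geq1$ for all $\alpha>0$.
Every $W$-orbit contains such a character. The automorphisms of Lemma
\ref{outer} preserve $U(L)$ and fix $\tT_0(L)$, so $\tau$ and $\tau\circ a$
have the same exponents. If $a\in P\otimes\oo_L^\times$, then $a(K)=K$,
because $K$ is generated by $T_0(\oo_L)$ and the groups $x_\alpha(\oo_L)$.

The next lemma is a variant of Kato's criterion for the spherical vector to
be cyclic \cite{Kat82}. Related results on the constituents of $I(\chi)$ for
covers may be found in \cite{GSS}.

\begin{lemma}\label{extremal}
Let $\chi$ be extremal, and let $\tau$ be an irreducible genuine
representation with exponent $\chi$. Then
$\tau\circ p(\varpi)\simeq\pi(\chi)$ for some $p\in P$. Moreover, $\chi$ is
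an exponent of $\pi(\chi)$.
\end{lemma}
\begin{proof}
Let $\chi$ be arbitrary for the moment. For $p\in P$ and $a=p(\varpi)$, the
function $\phi_K\circ a^{-1}$ belongs to $I(\chi)$ and is fixed by $a(K)$.
We claim that these functions generate $I(\chi)$ if $\chi_\alpha\neq q$ for
all $\alpha>0$.

We have $a^{-1}(\dot w^{-1})=h(w^{-1}p-p)\,\dot w^{-1}$. For a simple
reflection, this follows from $a^{-1}(w_\alpha(1))=h_\alpha(c)w_\alpha(1)$
with $c=\varpi^{-\langle\alpha,p\rangle}$. The general case follows by
induction on the length, since $h$ is $W$-equivariant. Now substitute
$u\mapsto a(u)$ in the integral defining $\lambda_w$. The Jacobian cancels
the value of $\delta_B^{1/2}$ at $h(w^{-1}p-p)$, and we get
\begin{equation}\label{functional}
\lambda_w(\phi_K\circ a^{-1})=\chi\big(h(w^{-1}p-p)\big)\,\lambda_w(\phi_K).
\end{equation}
Let $\psi_p$ be the projection of $\phi_K\circ a^{-1}$ to $I(\chi)^{\Iw}$.
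Its coordinates in the basis $(\phi_x)$ are regular functions of $\chi$. If
$p$ is dominant, then $a(K)$ contains $T_0(\oo_L)U^-(\mathfrak{p}_L)$. In
this case $\psi_p$ is an average over $U(\oo_L)$, so $\lambda_w(\psi_p)$ is
also given by \eqref{functional}.

We apply a theorem of Steinberg \cite{Ste75} to the root system
$\{n_\alpha\alpha^\vee\}$. It provides weights $p_x\in P$, $x\in W$, such
that
$$\det(e^{wp_x})_{w,x\in W}=\prod_{\alpha>0}(1-e^{n_\alpha\alpha^\vee})^{|W|/2}$$
up to a unit of $\Z[P]$. Adding a fixed weight to all the $p_x$, we may
assume that they are dominant. Each positive root is made negative by
$|W|/2$ elements of $W$. So (U3) and \eqref{functional} show that the
determinant of $(\psi_{p_x})_x$ in the basis $(\phi_x)_x$ is
$$u(\chi)\prod_{\alpha>0}(1-q^{-1}\chi_\alpha)^{|W|/2},$$
where $u$ is a nowhere vanishing regular function. This holds on a non-empty
open set of $\chi$, hence for all $\chi$. The claim now follows from (U1).

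Let $\chi$ be extremal. Since $\tau$ embeds in $I(\chi)$, its contragredient
is a quotient of $I(\chi^{-1})$. The claim applies to $\chi^{-1}$, with
$\varepsilon^{-1}$ in place of $\varepsilon$. Hence the contragredient of
$\tau$, and so $\tau$ itself, has a non-zero vector fixed by some $a(K)$.
Then $\tau\circ a$ has a $K$-fixed vector and the exponent $\chi$, so it is
$\pi(\chi)$. For the last assertion, take for $\tau$ an irreducible
subrepresentation of $I(\chi)$.
\end{proof}

\section{The norm map}\label{norm}
From now on, except in the proofs of Theorem \ref{main}, the extension $E/F$
is cyclic of prime degree $l\nmid2nd|W|$. Let $\sigma$ be a generator of
$\Gamma={\rm Gal}(E/F)$, and put $E_v=E\otimes_FF_v$. The archimedean places
split in $E$, as $l$ is odd. For $\delta$ in $G(E)$ or $G(E_v)$, set
$N\delta=\delta\sigma(\delta)\cdots\sigma^{l-1}(\delta)$. The
$\sigma$-conjugates of $\delta$ are the elements $g^{-1}\delta\sigma(g)$,
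and their norms are $g^{-1}(N\delta)g$.

\subsection{Conjugacy classes}
\begin{lemma}\label{tori}
Let $T$ be a maximal torus of $G$ over $F$ (resp.\ over $F_v$). Then
$H^1(\Gamma,T(E))$ (resp.\ $H^1(\Gamma,T(E_v))$) is trivial. In the global
case, an element of $T(F)$ which lies in $NT(E_v)$ for all $v$ lies in
$NT(E)$.
\end{lemma}
\begin{proof}
The torus $T$ is split by a Galois extension $M$ whose degree $m$ divides
$d|W|$. The $m$-th power map of $T$ factors through the restriction of
scalars of the split torus $T_M$. For the latter, the two assertions are
Hilbert's Theorem 90 and the Hasse norm theorem. So the obstruction groups
for $T$ are killed by $m$. They are also killed by $l$.
\end{proof}

We will use two consequences, both locally and globally. Strongly regular
elements of $G(F)$ which are conjugate in $G(E)$ are conjugate in $G(F)$.
Elements of $T(E)$ with the same norm are $\sigma$-conjugate under $T(E)$.

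\begin{proposition}\label{classes}
Let $\delta\in G(E)$ have strongly regular norm. After $\sigma$-conjugation,
$\gamma=N\delta$ lies in $G(F)$ and $\delta$ lies in $T(E)$, where $T$ is
the centralizer of $\gamma$. The $\sigma$-centralizer of $\delta$ is then
$T$. The map $\delta\mapsto\gamma$ is a bijection from the set of these
$\sigma$-conjugacy classes onto the set of strongly regular conjugacy
classes of $G(F)$ such that $\gamma\in NT(E_v)$ for all $v$.
\end{proposition}
\begin{proof}
Since $\sigma(N\delta)=\delta^{-1}(N\delta)\delta$, the geometric conjugacy
class $C$ of $N\delta$ is defined over $F$. It meets a maximal $F$-torus
$T_1$ in $|W|$ geometric points, so some Galois orbit of these points has
cardinality prime to $l$. Hence there is an extension $M/F$, of degree $m$
prime to $l$, which splits $T_1$ and over which $C\cap T_1$ has a point.

Consider the quotient stack $[C/G]$, whose objects are $G$-torsors with an
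equivariant map to $C$. It is a gerbe, banded by an $F$-torus $T'$ which
splits over $M$. It has an object over $M$, and an object $y$ over $E$ given
by $N\delta$. In both, the torsor is trivial. The class of the gerbe in
$H^2(F,T')$ is killed by $m$ and by $l$, so there is an object $x$ over $F$.

The difference between $y$ and $x_E$ is a class $c\in H^1(E,T')$. It is
killed by $m$. It is $\Gamma$-invariant, because $\sigma(N\delta)$ is
$G(E)$-conjugate to $N\delta$. Thus ${\rm res}({\rm cor}(c))=lc$, and $c$ is
the restriction of a class in $H^1(F,T')$. After twisting $x$ by this class,
we have $x_E\simeq y$. The torsor underlying $x$ is then trivial over $E$.
It is also trivial over $M$, since $H^1(M,T')=0$. Over a number field, a
torsor under a connected linear group is trivial if it becomes trivial over
extensions of coprime degrees (\cite[Corollaire 4.8]{San81}, completed by
\cite{Che89} for $E_8$). So $x$ is given by a point $\gamma\in C(F)$ which
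is $G(E)$-conjugate to $N\delta$.

We may now assume that $N\delta=\gamma$. Then
$\gamma=\sigma(\gamma)=\delta^{-1}\gamma\delta$, so $\delta\in T(E)$. If
$g^{-1}\delta\sigma(g)=\delta$, then $g$ commutes with $\gamma$, hence with
$\delta$, and $\sigma(g)=g$. The last assertion follows from Lemma
\ref{tori}.
\end{proof}

\subsection{The norm on the cover}\label{cover_norm}
Let $\tG(E_v)$ be the quotient of $\prod_{w\mid v}\tG(E_w)$ by the kernel of
the product map $\prod_{w\mid v}\mu_n\to\mu_n$. The map
$i:\tG(F_v)\to\tG(E_v)$ is $\zeta\mapsto\zeta^l$ on $\mu_n$. So it is an
isomorphism onto the inverse image of $G(F_v)$. For a maximal $F_v$-torus
$T$ and $\td\in\tT(E_v)$, we define $N\td\in\tT(F_v)$ by
$$i(N\td)=\td\,\sigma(\td)\cdots\sigma^{l-1}(\td).$$
We have $N(\zeta\td)=\zeta N\td$ and $N(i(\tilde x))=\tilde x^l$. The same
formula defines an adelic norm, which is the product of the local ones. By
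Subsection \ref{covers}, it takes the canonical lift of $\delta\in T(E)$ to
the canonical lift of $N\delta$.

A strongly regular $\gamma\in G(F_v)$, with centralizer $T$, is called
\emph{good} if its lifts are central in $\tT(F_v)$. Let $[\,,]_F$ and
$[\,,]_E$ be the $\mu_n$-valued commutator pairings on $T(F_v)$ and
$T(E_v)$.

\begin{lemma}\label{good}
Let $\gamma=N\delta$ be strongly regular, with $\delta\in T(E_v)$. Then
$[\delta,t]_E=[\gamma,t]_F$ for all $t\in T(F_v)$. If $\gamma$ is good, the
elements $\td\in\tT(E_v)$ with a given norm $\tg$ form a single
$\sigma$-conjugacy class under $T(E_v)$.
\end{lemma}
\begin{proof}
The pairing $[\,,]_E$ is $\Gamma$-invariant, and it restricts to $[\,,]_F^l$
on $T(F_v)$. So $[\delta,t]_E^l=[\gamma,t]_E=[\gamma,t]_F^l$, which gives
the first assertion. If $\gamma$ is good and $t\in T(E_v)$, then
$[\gamma,t]_E^l=[\gamma,Nt]_E=1$. Thus $\sigma$-conjugation by $T(E_v)$ does
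not change $N\td$. The second assertion follows from Lemma \ref{tori} and
the relation $N(\zeta\td)=\zeta N\td$.
\end{proof}

\section{Comparison of orbital integrals}\label{orbital}
\subsection{}
Let $f$ and $\varphi$ be test functions on $\tG(F_v)$ and $\tG(E_v)$. Let
$\gamma$ be strongly regular with centralizer $T$, and let
$\delta\in T(E_v)$ have norm $\gamma$, if there is such an element. When
$\gamma$ is good, we put
$$O(\tg,f)=\int_{T(F_v)\backslash G(F_v)}f(g^{-1}\tg g)\,dg,\qquad
TO(\td,\varphi)=\int_{T(F_v)\backslash G(E_v)}\varphi(g^{-1}\td\sigma(g))\,dg,$$
with the same measure on $T(F_v)$ on both sides. When $\gamma$ is not good,
both integrands transform under a non-trivial character of $T(F_v)$, by
Lemma \ref{good}. We then define both integrals to be zero.

We say that $f$ and $\varphi$ \emph{match} if
$$TO(\td,\varphi)=O(N\td,f)$$
for all such $\td$, and if $O(\tg,f)=0$ whenever $\gamma\notin NT(E_v)$. By
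Lemma \ref{good}, it is enough to check the equality for one $\td$ above
each good conjugacy class of norms.

\subsection{Split places}
Let $v$ split in $E$. We number the places above $v$ so that
$\sigma(g_1,\dots,g_l)=(g_2,\dots,g_l,g_1)$, and we use the product measure
on $G(E_v)=G(F_v)^l$.

\begin{lemma}\label{split}
The functions $f_1*\cdots*f_l$ and $f_1\otimes\cdots\otimes f_l$ match.
\end{lemma}
\begin{proof}
The element $\td=(\tg,1,\dots,1)$ has norm $\tg$. The integrand of its
twisted orbital integral is
$f_1(g_1^{-1}\tg g_2)f_2(g_2^{-1}g_3)\cdots f_l(g_l^{-1}g_1)$. Integrating
over $g_2,\dots,g_l$ gives $(f_1*\cdots*f_l)(g_1^{-1}\tg g_1)$.
\end{proof}

\subsection{Unit elements}
The following is the fundamental lemma for the unit on a cover. The
bijection in the proof is that of \cite{Kot86}. We choose it of $l$-power
order, so that its effect on the cover can be computed.

\begin{proposition}\label{unit}
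Let $v\nmid l$ be a tame place which is inert in $E$. Then $e_{K_{F_v}}$ and
$e_{K_{E_v}}$ match.
\end{proposition}
\begin{proof}
For $L/F_v$ unramified, put $X_L=G(L)/K_L$. The set $\tG(L)/K_L$ is a
$\mu_n$-torsor over $X_L$. If a $\mu_n$-equivariant permutation $\theta$ of
it fixes $x\in X_L$, then $\theta$ acts on the fibre over $x$ by an element
$s_L(\theta,x)\in\mu_n$. For good $\gamma$, we have
\begin{equation}\label{count}
O(\tg,e_{K_{F_v}})=\sum_{y}\frac{\varepsilon(s_{F_v}(\tg,y))^{-1}}{\vol(T(F_v)_y)},
\qquad
TO(\td,e_{K_{E_v}})=\sum_{x}\frac{\varepsilon(s_{E_v}(\td\sigma,x))^{-1}}{\vol(T(F_v)_x)}.
\end{equation}
Here $y$ and $x$ run over the $T(F_v)$-orbits in the fixed point sets
$X_{F_v}^{\gamma}$ and $X_{E_v}^{\delta\sigma}$, and the denominators are
the volumes of the stabilizers. Since $(\delta\sigma)^l=\gamma$, both sets
are empty unless $\gamma$ lies in a compact subgroup. We assume that it
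does.

As $v\nmid l$, we can write $\gamma=\gamma_0\eta^l$ in the closure of
$\langle\gamma\rangle$, where $\gamma_0$ has finite $l$-power order and
$\eta$ has pro-order prime to $l$. Let $L_\infty\supset E_v$ be the
unramified $\Z_l$-extension of $F_v$. Let $\rho$ be a topological generator
of its Galois group which extends $\sigma$. Let $D$ be the group of elements
of $l$-power order in $T(L_\infty)$. The absolute Galois group of $L_\infty$
acts on $X_*(T)\otimes\mu_{l^\infty}$ through a finite group of order prime
to $l$. So $D$ is a direct summand of this module, and
$D\simeq(\mathbb{Q}_l/\Z_l)^r$ for some $r$. The kernel of $\rho^l-1$ on $D$
lies in the torsion of $T(E_v)$, which is finite. Hence $\rho^l-1$ is
surjective on $D$. Choose $c\in D$ and define $\delta_0$ by
$$c^{-1}\rho^l(c)=\gamma_0,\qquad\delta_0=c^{-1}\rho(c).$$
Then $\delta_0\in T(E_v)$ and $N\delta_0=\gamma_0$. In particular, $\gamma$
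is the norm of $\delta=\delta_0\eta$.

Let $L\subset L_\infty$ be a finite extension of $E_v$ with $c\in T(L)$. By
Lang's theorem, $X_{F_v}$ and $X_{E_v}$ are the fixed points of $\rho$ and
$\rho^l$ in $X_L$. For $y=cx$, we have
$$\rho(y)=c\,\delta_0\rho(x),\qquad\rho^l(y)=c\,\gamma_0\rho^l(x).$$
So $x\mapsto cx$ is a $T(F_v)$-equivariant bijection from
$X_{E_v}^{\delta_0\sigma}$ onto $X_{F_v}^{\gamma_0}$. The elements
$\delta_0\sigma$ and $\eta$ commute and have coprime pro-orders. Hence a
point is fixed by $\delta\sigma$ if and only if it is fixed by both of them.
The same applies to $\gamma$, $\gamma_0$ and $\eta$. Taking the fixed points
of $\eta$, we get a $T(F_v)$-equivariant bijection
$X_{E_v}^{\delta\sigma}\to X_{F_v}^{\gamma}$.

It remains to compare the roots of unity. Since $l\nmid n$, an element of
$l$-power order in a torus has a unique lift of $l$-power order. This lift
is central in the covering torus. Let $\tilde c$, $\td_0$ and $\tg_0$ be
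these lifts, and let $\tilde\eta\in\tT(F_v)$ be any lift of $\eta$. Put
$\td=\td_0\,i(\tilde\eta)$, so that $\tg=N\td=\tg_0\tilde\eta^l$. The
permutations $\td_0\sigma$ and $\tg_0$ have $l$-power order, so they act
trivially on the fibres over their fixed points. Thus, for
$x\in X_{E_v}^{\delta\sigma}$ and $y=cx$,
$$s_{E_v}(\td\sigma,x)=s_{E_v}(i(\tilde\eta),x),\qquad
s_{F_v}(\tg,y)=s_{F_v}(\tilde\eta,y)^l.$$
Put $m=[L:E_v]$, a power of $l$. Since $\tilde c$ commutes with the image of
$\tilde\eta$ in $\tG(L)$, we have
$$s_{E_v}(i(\tilde\eta),x)^m=s_L(i(\tilde\eta),x)=s_L(i(\tilde\eta),y)
=s_{F_v}(\tilde\eta,y)^{lm}.$$
Therefore $s_{E_v}(\td\sigma,x)=s_{F_v}(\tg,y)$, and the two sums in
\eqref{count} agree term by term.
\end{proof}

\subsection{Functions supported near the identity}
At the remaining places we use Harish-Chandra's descent. Here $v$ may divide
$nl$, and it may ramify in $E$.

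\begin{proposition}\label{small}
Let $v$ be a finite place which does not split in $E$. Every test function
$f$ supported over a sufficiently small neighbourhood of $1$ in $G(F_v)$ has
a matching function.
\end{proposition}
\begin{proof}
Fix a faithful representation of $G$. Let $\mathcal{U}_r$ be the set of
$x\in G(F_v)$ all of whose eigenvalues satisfy $|\lambda-1|<r$. It is open,
closed and invariant under conjugation. We take $r$ small. The logarithm
then shows that $x\mapsto x^l$ is a homeomorphism from $\mathcal{U}_r$ onto
$\mathcal{U}_{|l|r}$, and the same holds over $E_v$. Moreover, no eigenvalue
of $\Ad(x)$, $x\in\mathcal{U}_r$, is a non-trivial $l$-th root of unity.
Consider the map
\begin{equation}\label{slice}
G(F_v)\backslash\big(G(E_v)\times\mathcal{U}_r\big)\longrightarrow G(E_v),
\qquad(g,x)\longmapsto g^{-1}x\sigma(g),
\end{equation}
where $h\in G(F_v)$ sends $(g,x)$ to $(hg,hxh^{-1})$.

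Suppose that $g^{-1}x\sigma(g)=y$ with $x,y\in\mathcal{U}_r$. Taking norms
gives $g^{-1}x^lg=y^l$. So $g^{-1}xg=y$, and $\sigma(g)=g$. Thus
\eqref{slice} is injective. It is also submersive, since
$\sigma-\Ad(x^{-1})$ is invertible on the elements of trace zero in
${\rm Lie}(G)(E_v)$. Hence it is an open embedding.

Let $f$ be supported over $\mathcal{U}_{|l|r}$. Choose
$\beta\in C_c^\infty(G(E_v))$ with integral $1$. Define a test function,
supported over the image of \eqref{slice}, by
$$\varphi\big(g^{-1}i(\tilde x)\sigma(g)\big)=
\int_{G(F_v)}\beta(hg)\,f(h\tilde x^lh^{-1})\,dh.$$
If a strongly regular $\gamma$ lies in $\mathcal{U}_{|l|r}$, then
$\gamma=x^l=Nx$ with $x\in\mathcal{U}_r\cap T(F_v)$. For good $\gamma$,
Fubini's theorem gives $TO(i(\tilde x),\varphi)=O(\tilde x^l,f)$. If
$\gamma\notin\mathcal{U}_{|l|r}$, a comparison of eigenvalues shows that
both integrands vanish.
\end{proof}

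\subsection{Elementary functions}
We now match the functions $f_t$ of (U2). They play the role of the
elementary functions of \cite{Lab90}.

\begin{proposition}\label{elementary}
Let $v$ be a tame place at which $G$ splits, and let $t\in\Lambda_{F_v}$ be
strictly dominant. Then $f_t$ is supported over strongly regular elements.
If $v$ is inert in $E$, then $f_{t^l}$ matches the function $f_{i(t)}$ on
$\tG(E_v)$.
\end{proposition}
\begin{proof}
Let $(L,\theta)$ be $(F_v,{\rm id})$ or, in the inert case, $(E_v,\sigma)$.
Let $\Iw$ and $\delta_B$ refer to $L$. We first work in $G(L)$. Suppose that
$g^{-1}s\theta(g)=s'$ with $s,s'\in tT_0(\oo_L)$. Then $g$ conjugates the
norm of $s$ to the norm of $s'$, and both norms are strictly dominant. So
$g\in T_0(L)$. It follows that the map
$$T_0(\oo_L)\backslash\big(\Iw\times tT_0(\oo_L)\big)\longrightarrow\Iw t\Iw,
\qquad(k,s)\longmapsto k^{-1}s\theta(k),$$
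is injective. Its Jacobian is the absolute value of the determinant of
$1-\Ad(s)\theta$ on the $F_v$-space
${\rm Lie}(U)(L)\oplus{\rm Lie}(U^-)(L)$, which is $\delta_B(t)^{-1}$. So
its image is compact, of volume
$\delta_B(t)^{-1}\vol(\Iw)=\vol(\Iw t\Iw)$. Hence the map is bijective. For
$L=F_v$, this gives the first assertion.

For $s\in tT_0(\oo_L)$, we also see that $g^{-1}s\theta(g)$ lies in
$\Iw t\Iw$ exactly when $g\in T_0(L)\Iw=T_0(F_v)\Iw$. Let $u\in
T_0(\oo_{E_v})$ and $\td=i(t)u$, so that $N\td=t^lNu$. If this element is
good, we get
$$TO(\td,f_{i(t)})=\frac{\delta_{B(E_v)}^{1/2}(t)}{\vol(T_0(\oo_{F_v}))}
=\frac{\delta_{B(F_v)}^{1/2}(t^l)}{\vol(T_0(\oo_{F_v}))}=O(N\td,f_{t^l}).$$
The norm maps $T_0(\oo_{E_v})$ onto $T_0(\oo_{F_v})$. So we have treated all
the classes which meet $t^lT_0(\oo_{F_v})$. For the other classes, both
integrals vanish, by the bijection above and Lemma \ref{tori}.
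\end{proof}

\section{Base change of cuspidal representations}\label{global}
\subsection{The trace identity}
Since $l\nmid d$, the groups $G$ and $G_E$ have the same rational
characters. So $i$ identifies the groups $A$ attached to $F$ and to $E$. Let
$I_\sigma$ be the unitary operator on the space of $R_E$ given by
$(I_\sigma u)(x)=u(\sigma^{-1}x)$.

\begin{proposition}\label{trace}
Let $f=\otimes f_v$ and $\varphi=\otimes\varphi_v$ be test functions which
match at every place. Assume the following.
\begin{enumerate}
\item At some finite place $v_0$, the function $f_{v_0}$ is supported over
strongly regular elements, and $\varphi_{v_0}$ is supported over elements
with strongly regular norm.
\item Either $G_E$ is anisotropic modulo its centre, or there are two other
finite places $v_1,v_2$, split in $E$, at which $f_v$ is cuspidal and
$\varphi_v$ is a tensor product of cuspidal functions.
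\end{enumerate}
Then $R_F(f)$ and $R_E(\varphi)$ are of trace class, their images consist of
cuspidal functions, and
$$\tr R_F(f)=l^{\dim A}\,\tr\big(R_E(\varphi)I_\sigma\big).$$
\end{proposition}
\begin{proof}
The images are cuspidal, either by the condition at $v_1$ or because there
is no proper rational parabolic subgroup. So the operators are of trace
class, by Subsection \ref{cusp}. Their kernels are continuous, and hence the
traces are the integrals over the diagonal \cite{Bri91}. On the diagonal,
the kernels of $R_F(f)$ and $R_E(\varphi)I_\sigma$ are
\begin{equation}\label{kernels}
\sum_{\gamma\in G(F)}\int_Af(x^{-1}a\gamma x)\,da,\qquad
\sum_{\delta\in G(E)}\int_A\varphi\big(x^{-1}i(a)\delta\sigma(x)\big)\,da.
\end{equation}
By (1), only strongly regular $\gamma$ and $N\delta$ occur.

We first reduce to the case where only elliptic elements occur. This is
automatic in the anisotropic case. Otherwise, let $\kappa:G\to G/\!/G$ be
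the adjoint quotient. In a non-zero term of \eqref{kernels}, the element $a$
lies in a fixed compact set, as one sees by applying the rational characters
of $G$. So $\kappa(\gamma)$ and $\kappa(N\delta)$ are $F$-points of the
affine variety $G/\!/G$ which lie in a fixed compact set of adelic points.
They are therefore finite in number. Let $\Omega$ be a compact open set of
strongly regular points of $(G/\!/G)(F_{v_2})$ which contains them.
Multiplying $f_{v_2}$ by $1_\Omega\circ\kappa$ and $\varphi_{v_2}$ by
$1_\Omega\circ\kappa\circ N$ does not change \eqref{kernels}. The elliptic
and the non-elliptic points of $\Omega$ form two compact open subsets.
Accordingly, the new functions decompose as $f'+f''$ and
$\varphi'+\varphi''$, and both $(f',\varphi')$ and $(f'',\varphi'')$ are
matching pairs.

The non-elliptic regular orbital integrals of a cuspidal function vanish, by
parabolic descent. So all the orbital integrals of $f''$ vanish. By
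matching, so do all the twisted orbital integrals of $\varphi''$. Now keep
the components away from $v_2$ fixed. By cuspidality at $v_1$, the two
traces are defined for every test function at $v_2$. They are distributions
which are invariant under conjugation and $\sigma$-conjugation respectively.
Over $\Omega$, the fibres of $\kappa$ and $\kappa\circ N$ are finite unions
of closed orbits. Each orbit carries no invariant genuine distribution other
than the multiples of its orbital integral. By Bernstein's localization
principle \cite[1.4]{Ber84}, the invariant distributions supported on fibres
span a weakly dense subspace of the invariant distributions. Hence $f''$ and
$\varphi''$ contribute zero to the traces. We replace $f_{v_2}$ and
$\varphi_{v_2}$ by $f'$ and $\varphi'$.

The sums \eqref{kernels} now run over elliptic elements. They are absolutely
integrable: this only involves $|f|$ and $|\varphi|$, which are functions on
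the linear groups, and there it is standard (see \cite{LW13}). We choose the
representatives $\delta\in T(E)$ given by Proposition \ref{classes}, and we
unfold. With $c_T=\vol(AT(F)\backslash T(\A_F))$, we get
$$\tr R_F(f)=\sum_{\gamma}c_T\int_AO(a\gamma,f)\,da,\qquad
\tr\big(R_E(\varphi)I_\sigma\big)=\sum_{\delta}c_T\int_ATO(i(a)\delta,\varphi)\,da.$$
Here the sums run over classes, and the adelic orbital integrals are the
products of the local ones. A class which is not good at some place
contributes the integral of a non-trivial character of
$AT(F)\backslash T(\A_F)$. This is zero, in agreement with our convention.

By matching, a class $\gamma$ contributes only if it is a norm at every
place. By Proposition \ref{classes}, it is then the norm of a unique class
$\delta$. By Subsection \ref{cover_norm}, we have
$N(i(a)\delta)=a^l\gamma$ in $\tG(\A_F)$. Hence
$TO(i(a)\delta,\varphi)=O(a^l\gamma,f)$. The change of variable
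$a\mapsto a^l$ completes the proof.
\end{proof}

\subsection{Extensions of prime degree}\label{setup}
Let $\pi$ satisfy (H). In the first case of (H), call the two places $v_1$
and $v_2$. Let $S$ be a finite set of places of $F$, containing $v_1$, $v_2$
and the archimedean places. We require that every $v\notin S$ is tame, prime
to $l$ and unramified in $E$, and that $\pi_v$ has a $K_{F_v}$-fixed vector.
Fix a place $v_0\notin S$ which splits in $E$ and at which $G$ splits.

For each non-split $v\in S$, choose a compact open subgroup $J_v$ so small
that $\pi_v^{J_v}\neq0$ and that Proposition \ref{small} applies to
$e_{J_v}$. Fix a matching function $\varphi_v$, and a compact open subgroup
$J'_v$ of $\tG(E_v)$ under which it is bi-invariant.

\begin{theorem}\label{prime}
Let $V$ be a finite set of inert places outside $S$ at which $G$ splits. For
each $v\in V$, let $\chi_v$ be an exponent of $\pi_v$. Then there is a
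genuine cuspidal representation $\Pi\simeq\Pi\circ\sigma$ of $\tG(\A_E)$
with the following properties.
\begin{enumerate}
\item $\Pi_w\simeq\pi_v$ for every split place $v\neq v_0$ and every
$w\mid v$.
\item $\Pi$ has non-zero vectors fixed by the Iwahori subgroups above $v_0$,
by $J'_v$ at the non-split $v\in S$, and by $K_{E_v}$ at the inert
$v\notin S\cup V$.
\item For $v\in V$, the character $(\chi_v)_{E_v}$ is an exponent of $\Pi_v$.
\end{enumerate}
\end{theorem}
\begin{proof}
The proof has three parts. In the first, we choose the test functions. In
the second, we cut the trace identity down to the representations with the
required split components. In the third, we isolate the exponents by
positivity.

\subsubsection{}
Let $\Sigma$ be the set of split places other than $v_0$. For $v\in\Sigma$,
choose $h_v=k_v*k_v^*$ with $\pi_v(k_v)\neq0$. We take $k_v$ cuspidal at
$v_1$ and $v_2$, and $k_v=e_{K_{F_v}}$ for $v\notin S$. Let $t=(t_v)$ be a
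strictly dominant element of
$\Lambda=\prod_{v\in V\cup\{v_0\}}\Lambda_{F_v}$. We define $f$ and
$\varphi$ by the following table.
$$
\begin{array}{l|l|l}
\text{place}&f_v&\varphi_v\\ \hline
v\in\Sigma&h_v*\cdots*h_v\ (l\text{ factors})&h_v\otimes\cdots\otimes h_v\\
v=v_0&f_{t_v}&f_{t_v}\otimes e_{\Iw}\otimes\cdots\otimes e_{\Iw}\\
v\in S\text{ non-split}&e_{J_v}&\text{as fixed above}\\
v\in V&f_{t_v^l}&f_{i(t_v)}\\
v\notin S\cup V\text{ inert}&e_{K_{F_v}}&e_{K_{E_v}}
\end{array}
$$
By Section \ref{orbital}, these functions satisfy the hypotheses of
Proposition \ref{trace}.

\subsubsection{}
Let $\mathcal{G}$ be the subgroup of $\tG(\A_F)$ formed from the places in
$\Sigma$. We also view it inside $\tG(\A_E)$, through the first place above
each $v\in\Sigma$. For $g\in\mathcal{G}$, the left translates of $f$ and
$\varphi$ by $g$ still satisfy the hypotheses of Proposition \ref{trace}, by
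Lemma \ref{split}. So the trace class operator
$$Z=R_F(f)\oplus\big(-l^{\dim A}R_E(\varphi)I_\sigma\big)$$
satisfies $\tr\big((R_F\oplus R_E)(g)Z\big)=0$ for all $g\in\mathcal{G}$.
The map $X\mapsto\tr(XZ)$ is ultraweakly continuous. By the bicommutant
theorem, it vanishes on the von Neumann algebra generated by $\mathcal{G}$.
This algebra contains the projection onto the isotypic subspace of
$\otimes_{v\in\Sigma}\pi_v$. Hence
\begin{equation}\label{identity}
\sum_{\pi'}m(\pi')\tr\pi'(f)=l^{\dim A}\sum_{\Pi}
\tr\big(R_E(\varphi)I_\sigma\mid\mathcal{H}_\Pi\big).
\end{equation}
Here $\pi'$ runs over the cuspidal representations which agree with $\pi$ on
$\Sigma$, and $m(\pi')$ is the multiplicity. On the right, $\mathcal{H}_\Pi$
is the $\Pi$-isotypic cuspidal subspace, and $\Pi$ agrees with $\pi$ at the
first place above each $v\in\Sigma$. The operator $I_\sigma$ permutes the
isotypic subspaces, so only those $\Pi$ with $\Pi\simeq\Pi\circ\sigma$
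contribute. These satisfy (1). We may also restrict the sum to those which
satisfy (2) and have Iwahori-fixed vectors at the places in $V$. By
Subsection \ref{cusp}, both sums then run over finite sets which do not
depend on $t$.

\subsubsection{}
We view \eqref{identity} as an identity of functions of $t$. At each place
outside $V\cup\{v_0\}$, the operator $\pi'_v(f_v)$ is positive, and it is
non-zero for $\pi'=\pi$. By (U2), the left side is therefore a combination
of characters of $\Lambda$ with non-negative coefficients. If $\chi_{v_0}$
is an exponent of $\pi_{v_0}$, then the character
\begin{equation}\label{character}
t\longmapsto\chi_{v_0}(t_{v_0})\prod_{v\in V}\chi_v(t_v)^l
\end{equation}
occurs with a strictly positive coefficient.

Again by (U2), the term of $\Pi$ on the right is a sum of matrix
coefficients of a finite dimensional representation of $\Lambda$. Its
eigencharacters have the form
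$t\mapsto\xi_{v_0}(t_{v_0})\prod_{v\in V}\xi_v(i(t_v))$, where $\xi_v$ is an
exponent of $\Pi_v$ for $v\in V$. The strictly dominant elements form a
semigroup which generates $\Lambda$. So this identity between matrix
coefficients of finite dimensional representations holds on all of
$\Lambda$. Decomposing it into generalized eigenspaces, we see that
\eqref{character} is an eigencharacter for some $\Pi$. For this $\Pi$, we
have $\xi_v(i(t_v))=\chi_v(t_v)^l$ for all $v\in V$. By \eqref{bc_char},
this is (3).
\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem \ref{main}(1)]
The group ${\rm Gal}(E/F)$ has odd order, so it is solvable by the
Feit--Thompson theorem. Thus $E/F$ is a tower of cyclic extensions of prime
degrees not dividing $2nd|W|$. We apply Theorem \ref{prime} at each step,
with $V$ empty. Property (1) shows that (H) passes to the next step.
\end{proof}

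\section{Base change at the inert places}\label{inert}
The representation in Theorem \ref{prime} depends on $V$, and its level is
not bounded as $V$ grows. In this section we bound the level by means of the
automorphisms of Lemma \ref{outer}.

\subsection{}
Let $G$ be split over $F$, and fix a pinning over $F$. We enlarge $S$ so
that the pinning is integral outside $S$, and so that the ring of
$S$-integers of $E$ is principal.

Let $a\in P\otimes E^\times$. The automorphisms $a_w$ of the groups
$\tG(E_w)$ preserve almost all the $K_{E_w}$. So they define an automorphism
$a$ of $\tG(\A_E)$. It fixes $A$ and $T_0(E)$, and it preserves the lifted
root subgroups of $G(E)$. Hence it preserves $G(E)$. It also permutes the
unipotent radicals of the rational parabolic subgroups. Thus $\Pi\circ a$ is
a genuine cuspidal representation whenever $\Pi$ is.

\begin{theorem}\label{split_group}
Let $G$ be split, let $E/F$ be cyclic of prime degree $l\nmid2n|W|$, and let
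$\pi$ satisfy {\rm(H)}. There is a genuine cuspidal representation $\Pi'$ of
$\tG(\A_E)$ such that $\Pi'_w$ is the base change of $\pi_v$ for all
$v\notin S\cup\{v_0\}$ and all $w\mid v$. In the first case of {\rm(H)}, it
is supercuspidal above $v_1$ and $v_2$.
\end{theorem}
\begin{proof}
For each inert $v\notin S$, write $\pi_v=\pi(\chi_v)$ with $\chi_v$
extremal. By Lemma \ref{extremal}, $\chi_v$ is an exponent of $\pi_v$. The
character $\xi_v=(\chi_v)_{E_v}$ is also extremal, since
$|\xi_v|=|\chi_v|^l$ as characters of $Y_{Q,n}$.

Let $V$ be a finite set of such places, and let $\Pi$ be given by Theorem
\ref{prime}. By Lemma \ref{extremal}, for each $v\in V$ there is $p_v\in P$
with $\Pi_v\circ p_v(\varpi_v)\simeq\pi(\xi_v)$. By the choice of $S$, there
is $a\in P\otimes E^\times$ with valuation $p_v$ at each $v\in V$, and with
valuation zero at all other places not above $S$. Put $\Pi^V=\Pi\circ a$.
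The elements of $P\otimes\oo_{E_w}^\times$ preserve $K_{E_w}$ and the
exponents, so they fix every unramified representation. Hence $\Pi^V$ is
unramified outside $S\cup\{v_0\}$. It is the base change of $\pi$ at the
places in $V$, and at the split places outside $S\cup\{v_0\}$. In the first
case of (H), it is still supercuspidal above $v_1$ and $v_2$.

We claim that the representations $\Pi^V$ lie in a finite set which does not
depend on $V$. Let $w$ lie above $S\cup\{v_0\}$. Since $P/P_0$ is finite,
the image of $P_0\otimes E_w^\times$ has finite index in
$P\otimes E_w^\times$. By Lemma \ref{outer}, there are only finitely many
possibilities for $a_w$ modulo inner automorphisms. If $w$ is archimedean,
then $\Pi_w\simeq\pi_v$, so $\Pi^V_w$ lies in a fixed finite set. If $w$ is
finite, then by (1) and (2) of Theorem \ref{prime}, $\Pi_w$ has a non-zero
vector fixed by a compact open subgroup which is independent of $V$. The
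same is then true of $\Pi^V_w$. The claim follows from Subsection
\ref{cusp}.

Let $V$ run through an increasing sequence which exhausts the inert places
outside $S$. Some representation $\Pi'$ occurs as $\Pi^V$ infinitely often,
and it has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Apply Theorem \ref{split_group} along a tower of cyclic extensions of prime
degree. The hypothesis (H) persists at each step, and unramified base change
is transitive.
\end{proof}

\begin{remark}\label{inner}
Let $G$ be an inner form of a split group, and assume that $Y_{Q,n}$ maps
onto $P$. Then $G$ splits at almost all places, and there the automorphisms
of Lemma \ref{outer} are inner. So the proof of Theorem \ref{split_group}
applies with $\Pi^V=\Pi$, and the conclusion of Theorem \ref{main}(2) holds
for $G$. The assumption is satisfied in types $G_2$, $F_4$ and $E_8$, where
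$P=P_0$. If such a group is compact at a real place, then it stays
anisotropic over every extension of odd degree. In that case (H) holds for
every genuine automorphic representation.
\end{remark}

\end{document}
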